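\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.3in,right=1.3in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dive}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Viscous flows with unbounded density]
{Uniqueness of finite energy solutions for 2D inhomogeneous viscous flows with unbounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible Navier--Stokes equations with variable density in the two-dimensional torus or in a smooth bounded planar domain. The initial density may vanish and may be unbounded, and the initial velocity only has finite kinetic energy. We prove that there is exactly one weak solution if the density lies in $L^q$ for some $q>2$ and its nonincreasing rearrangement satisfies an Osgood condition. This covers all exponentially integrable densities, hence those in $BMO$, and also a dense $G_\delta$ set of nonnegative $L^q$ functions. Uniqueness holds without assuming any energy inequality.

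The proof compares the Lagrangian momenta of two solutions in a negative Sobolev norm. The density is split into a bounded part and a small one, at a height that is adjusted along the evolution.
\end{abstract}
\keywords{Inhomogeneous Navier--Stokes equations, unbounded density, vacuum, weak solutions, uniqueness, Osgood condition}
\subjclass[2020]{35Q30, 35A02, 76D03, 76D05}
\maketitle

\section*{Introduction}

For a viscous incompressible fluid of constant density, finite kinetic energy is enough to construct a global weak solution, as has been known since the work of J.~Leray \cite{Leray}. In dimension two it is also enough for uniqueness, by the theorems of O.A.~Ladyzhenskaya \cite{Lady} and of J.-L.~Lions and G.~Prodi \cite{LP}. We ask here for which mass distributions this remains true when the density is not constant.

The density $\rho\geq0$, the velocity $u$ and the pressure $P$ then obey
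\begin{equation}\tag{INS}
\left\{\begin{aligned}
&\rho_t+\dive(\rho u)=0,\\
&(\rho u)_t+\dive(\rho u\otimes u)-\Delta u+\nabla P=0,\\
&\dive u=0
\end{aligned}\right.\qquad\hbox{in }\ \R_+\times\Omega,
\end{equation}
with initial data $(\rho_0,u_0)$ and, if there is a boundary, $u|_{\partial\Omega}=0$. We have set the viscosity equal to $1$. Smooth solutions satisfy
\begin{equation}\label{eq:energy}
\|(\sqrt\rho\,u)(t)\|_{L^2}^2+2\int_0^t\|\nabla u\|_{L^2}^2\,d\tau=\|\sqrt{\rho_0}\,u_0\|_{L^2}^2,
\end{equation}
and the distribution function of $\rho(t)$ does not depend on $t$. From these two facts, global weak solutions were obtained by A.V.~Kazhikhov \cite{Kaz}, J.~Simon \cite{Simon} and P.-L.~Lions \cite{PLL}. The last reference also allows unbounded densities, and it raises the question of uniqueness in dimension two.

Let us see what stands in the way. If $(\rho,u)$ and $(\wt\rho,\wt u)$ are two solutions and $\dot u:=u_t+u\cdot\nabla u$, then $w:=\wt u-u$ formally satisfies
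\begin{equation}\label{eq:relative}
\frac12\frac d{dt}\int_\Omega\wt\rho\,|w|^2+\int_\Omega|\nabla w|^2
=-\int_\Omega\wt\rho\,(w\cdot\nabla u)\cdot w-\int_\Omega(\wt\rho-\rho)\,\dot u\cdot w .
\end{equation}
Already for a constant density $M$, the first term on the right produces the Gronwall factor $\exp(CM\int\|\nabla u\|_{L^2}^2dt)$. For an unbounded density, one would like to truncate at height $M$ and let $M$ tend to infinity, as V.I.~Yudovich \cite{Yud} did with the Lebesgue exponent for the Euler equations. This requires a quantitative smallness of $w$ near $t=0$ to pay for the exponential. For finite energy data, the energy inequality only says that $\sqrt{\wt\rho}\,w$ tends to $0$, with no rate. Moreover, $\nabla u$ is in general not in $L^1(0,T;L^\infty)$, which is the usual tool for the last term of \eqref{eq:relative}.

\medbreak
Much is known for \emph{bounded} densities. Smooth positive ones were treated by O.A.~Ladyzhenskaya and V.A.~Solonnikov \cite{LS}. For densities that are only bounded above and below, uniqueness was proved by R.~Danchin and P.B.~Mucha \cite{DM13} for regular velocities, by M.~Paicu, P.~Zhang and Z.~Zhang \cite{PZZ} for $u_0\in H^s$ with $s>0$, and by R.~Danchin \cite{D} in a critical subspace of $L^2$. The space $L^2(\R^2)$ was reached by T.~Hao, F.~Shao, D.~Wei and Z.~Zhang \cite{HSWZ2}; see also S.~\v Skondri\'c \cite{Sk} and, for bounded domains, H.~Wang \cite{Wang}. In the presence of vacuum, $H^1$ velocities are treated in \cite{DM19,HSWZ1}. For $L^2$ velocities, A.~Violini \cite{Vio} proved uniqueness among immediately strong solutions when $\rho_0$ is the indicator function of a Lipschitz domain.

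For \emph{unbounded} densities, the closest work is that of J.-P.~Adogbo, P.B.~Mucha and M.~Szlenk \cite{AMS}, who ask how far beyond $L^\infty$ the theory extends. They construct a unique global strong solution for $u_0\in H^1_0$ if
$$\|\rho_0\|_{L^p}^2\log(1+\|\rho_0\|_{L^p})=o(\log p)\quad\hbox{as }\ p\to\infty,$$
or if $\rho_0$ has a positive lower bound and $\|\rho_0\|_{L^p}=o(p)$. They point out that $BMO$, the natural candidate, is out of reach of their method, and finite energy velocities are not covered. In the opposite direction, X.~Li \cite{Li} proved non-uniqueness on $\T^3$ for densities in $L^p$ with $p$ close to $1$.

\medbreak
Our goal is to prove uniqueness of weak solutions for \emph{every finite energy velocity} and for unbounded densities, with arbitrary vacuum. We assume that
\begin{equation}\label{eq:Lq}
0\leq\rho_0\in L^q(\Omega)\ \hbox{ for some }\ q\in(2,\infty),\qquad \rho_0\not\equiv0,
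\end{equation}
and that the rearrangement $\rho_0^*(s):=\inf\{\lambda\geq0:|\{\rho_0>\lambda\}|\leq s\}$ satisfies
\begin{equation}\label{eq:osgood}
\int_0^1\frac{ds}{s\,(1+\rho_0^*(s))}=\infty .
\end{equation}

Section \ref{s:results} contains the statements and an outline of the proof. In Section \ref{s:weak} we construct weak solutions that are regular for positive times. Section \ref{s:more} gives further bounds on these solutions, with a precise dependence on the height at which the density is cut. Uniqueness is proved in Section \ref{s:uniq}. The facts on the Stokes and transport equations that we use are gathered in the Appendix.

\medbreak\noindent{\bf Notation:}
Throughout, $\Omega$ is the torus $\T^2$ or a bounded domain of $\R^2$ with $C^\infty$ boundary. On the torus, $|x-x'|$ is the geodesic distance and $H^1_0$ means $H^1$. In a domain, densities and functions of $H^1_0$ are extended by zero. We denote by $\cV$ the set of smooth, compactly supported, divergence free vector fields on $\Omega$, and by $V$ its closure in $H^1$. We write
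$$\|f\|:=\|f\|_{L^2(\Omega)}\quad\hbox{and}\quad\|f\|_\rho:=\|\sqrt\rho\,f\|,$$
and $L^2_\sigma(\rho_0)$ is the closure of $\cV$ in $L^2(\rho_0\,dx)$. Repeated indices are summed. Unless otherwise stated, $C$ depends only on $\Omega$, on fixed Lebesgue exponents, and on $\|\rho_0\|_{L^1}$ and $\|\rho_0\|_{L^q}$. It never depends on the parameter $p$ introduced in Section~\ref{s:weak}.

\section{Results and strategy}\label{s:results}

We use the following notion of solution.

\begin{definition}\label{def:weak}
Let $0<T<\infty$. A pair $(\rho,u)$ is a \emph{weak solution} of (INS) on $(0,T)$ if
$$0\leq\rho\in L^\infty(0,T;L^2),\qquad u\in L^2(0,T;V),\qquad\sqrt\rho\,u\in L^\infty(0,T;L^2),$$
the mass equation holds in the sense of distributions with initial value $\rho_0$, and for all $\psi\in\cV$ and almost all $t$,
\begin{equation}\label{eq:weak}
\int_\Omega(\rho u)(t)\cdot\psi=\int_\Omega\rho_0u_0\cdot\psi+\int_0^t\!\!\int_\Omega(\rho u\otimes u-\nabla u):\nabla\psi .
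\end{equation}
The solution is global if this holds for every $T$.
\end{definition}

No energy inequality is required. Identity \eqref{eq:weak} only involves the orthogonal projection of $u_0\in L^2(\rho_0\,dx)$ onto $L^2_\sigma(\rho_0)$, so there is no loss in taking $u_0$ in that space.

Our first result provides a solution with additional regularity.

\begin{theorem}\label{thm:1}
Let $\rho_0$ satisfy \eqref{eq:Lq} and \eqref{eq:osgood}, and let $u_0\in L^2_\sigma(\rho_0)$. Then (INS) has a global weak solution with $\rho\in C([0,\infty);L^q)$ that satisfies \eqref{eq:energy} for all $t>0$. For all $0<t_0<T$ and $2<s<q$, we have
$$u\in H^1(t_0,T;V)\cap L^2(t_0,T;W^{2,s})\quad\hbox{and}\quad\dot u\in L^2(t_0,T;H^1_0).$$
If $u_0\in V$, then in addition $u\in L^\infty(\R_+;V)\cap L^1(0,T;W^{2,s})$.
\end{theorem}

The main result is that there is no other one.

\begin{theorem}\label{thm:2}
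Let $\rho_0$ satisfy \eqref{eq:Lq} and \eqref{eq:osgood}, and let $u_0\in L^2_\sigma(\rho_0)$. For every $T>0$, System (INS) has exactly one weak solution on $(0,T)$ with data $(\rho_0,u_0)$. For fixed $\rho_0$, the map $u_0\mapsto u$ is continuous from $L^2_\sigma(\rho_0)$ to $L^2(0,T;V)$.
\end{theorem}

Let us comment on Condition \eqref{eq:osgood}.
\begin{itemize}
\item Since $\rho_0^*(e^{-p})\leq e\|\rho_0\|_{L^p}$, it holds whenever $\int^\infty\|\rho_0\|_{L^p}^{-1}\,dp=\infty$. In particular it holds if $e^{c\rho_0}\in L^1$ for some $c>0$. This includes both classes of \cite{AMS} and, by the John--Nirenberg inequality, every density in $BMO$ or in the critical Sobolev space $H^1$.
\item It allows singularities of size $\log\frac1{|x|}\,\log\log\frac1{|x|}$, and it is preserved if $\rho_0$ is replaced by $0$ on any measurable set.
\item It does not force $\rho_0$ to have any integrability beyond \eqref{eq:Lq}. In fact we have the following.
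\end{itemize}

\begin{corollary}\label{cor:generic}
Let $2<q<\infty$. The cone of nonnegative $L^q$ functions contains a dense $G_\delta$ set such that, for each $\rho_0$ in this set and \emph{every} $u_0\in L^2_\sigma(\rho_0)$, System (INS) has a unique global weak solution.
\end{corollary}

\begin{remark}
We do not prove that \eqref{eq:osgood} is necessary. It has the following heuristic meaning. An eddy of size $2^{-k}$, density $\rho_0^*(4^{-k})$ and Reynolds number one has an energy of order $1/\rho_0^*(4^{-k})$. Condition \eqref{eq:osgood} says that a finite energy cannot supply such an eddy at every scale.
\end{remark}

We now outline the proof. For each large $p$, we cut the density at a height $M=M(p)$ above which it is exponentially small in $p$. Condition \eqref{eq:osgood} then means that the sum of $p/M(p)$ over dyadic $p$ diverges. As the total dissipation $\int\|\nabla u\|^2dt$ is finite, it suffices to show that two solutions cannot separate without spending a dissipation of order $p/M(p)$ for each $p$. This takes three steps.

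The first step is to derive estimates in which $M$ enters only through the product $M\int\|\nabla u\|^2dt$, and does so linearly. We work with convective derivatives, as in \cite{Hoff95,D}, and treat the pressure by the Hardy space estimate of \cite{CLMS}, as in \cite{Des}. We then divide the resulting inequalities by the quantities being estimated, a device of C.~Foias, C.~Guillop\'e and R.~Temam \cite{FGT}.

The second step is to replace \eqref{eq:relative} by an estimate one derivative lower. In that norm the difference of two solutions is $O(t^\gamma)$ for some $\gamma>0$, which supplies the missing rate. As observed in \cite{D} for the linearized momentum equation, the quantity that can be estimated in $H^{-1}$ is the solenoidal part of the momentum. We apply this to the difference of the Lagrangian velocities. That difference was used by D.~Hoff \cite{Hoff06} for compressible flows, and the mass-weighted distance between flows that goes with it appears in \cite{Loeper,PV}. The new point is Proposition \ref{p:stab}. It requires only Definition \ref{def:weak} of the second solution, and it has no logarithmic loss despite the vacuum. Any such loss would change Condition \eqref{eq:osgood}.

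The last step is to choose $p$ at each time according to the distance between the two solutions, and to add up the costs.

\smallbreak
On the torus, a Galilean change of frame allows us to assume from now on that $\int\rho_0u_0=0$. By \eqref{eq:weak}, every weak solution then satisfies $\int\rho u=0$.

\section{Weak solutions that are regular for positive times}\label{s:weak}

In this section we prove Theorem \ref{thm:1}.

\subsection{Splitting the density}

Fix $r\in(2,q)$. Since $|\{\rho_0>\rho_0^*(s)\}|\leq s$, H\"older's inequality gives
$$\|(\rho_0-\rho_0^*(s))_+\|_{L^r}\leq s^{\frac1r-\frac1q}\|\rho_0\|_{L^q}.$$
Hence we can fix $b\geq1$ such that, with
$$M=M(p):=1+\rho_0^*(e^{-bp})\quad\hbox{and}\quad\eps=\eps(p):=e^{-3p},$$
we have
\begin{equation}\label{eq:tail0}
\|(\rho_0-M+1)_+\|_{L^r}\leq\eps^2\quad\hbox{for all }\ p\geq1 .
\end{equation}
The function $M$ is nondecreasing, and \eqref{eq:osgood} reads $\int_1^\infty dp/M(p)=\infty$. Therefore $\sum_k2^k/M(2^k)=\infty$. The terms with $M(2^k)>4^k$ have a finite sum, so
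\begin{equation}\label{eq:sum}
\sum_{p\in\cG}\frac p{M(p)}=\infty,\quad\hbox{where}\quad\cG:=\bigl\{p=2^k:\ k\geq k_0,\ M(p)\leq p^2\bigr\}.
\end{equation}
The integer $k_0$ will be fixed in Proposition \ref{p:diff}.

We call a function $\rho\geq0$ \emph{admissible} if
$$\|\rho\|_{L^1}\geq\tfrac12\|\rho_0\|_{L^1},\quad\|\rho\|_{L^q}\leq2\|\rho_0\|_{L^q},\quad
\|(\rho-M)_+\|_{L^r}\leq\eps^2\ \hbox{ for all }p\geq1 .$$
This only depends on the distribution function of $\rho$. By \eqref{eq:flow}, the density of any weak solution is thus admissible at all times. Given $p$, we write
$$\rho=\rho^\flat+\rho^\sharp\quad\hbox{with}\quad\rho^\flat:=\min(\rho,M).$$
For admissible $\rho$, H\"older's inequality yields
\begin{equation}\label{eq:split}
\|\rho^\flat g\|\leq\sqrt M\|g\|_\rho,\qquad\|\rho^\sharp g\|_{L^{4/3}}\leq C\eps\|g\|_\rho,\qquad\|\rho g\|_{L^{4/3}}\leq C\|g\|_\rho .
\end{equation}
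We shall use without comment the inequality $\|f\|_{L^s}\leq C_s\|\nabla f\|$, $s<\infty$. It holds for $f\in H^1_0$ in a domain, and on the torus if $\int f=0$ or if $\int\rho f=0$ for some admissible $\rho$.

The next lemma replaces Ladyzhenskaya's inequality. It needs no lower bound on the density. The Stokes solution operator $S$ is defined in the Appendix.

\begin{lemma}\label{l:tri}
Let $\rho$ be admissible, $p\geq1$ and $g\in L^2(\rho\,dx)$, with $\int\rho g=0$ on the torus. Let $\phi=S(\rho g)$, let $\pi$ be the associated pressure, and set
$$K:=\sqrt M\,\|g\|_\rho\bigl(\|\nabla\phi\|+\eps\|g\|_\rho\bigr).$$
Then
\begin{align}
\|\nabla\phi\|_{L^4}^2&\leq CK,\label{eq:tri1}\\
\Bigl|\int_\Omega\pi\,\partial_iv^k\partial_k\phi^i\Bigr|&\leq CK\|\nabla v\|\quad\hbox{for all }\ v\in H^1_0,\label{eq:tri2}\\
\Bigl|\int_\Omega\rho g\cdot(v\cdot\nabla\phi)\Bigr|&\leq CK\|\nabla v\|\quad\hbox{for all }\ v\in V.\label{eq:tri3}
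\end{align}
\end{lemma}

\begin{proof}
Let $(\phi^\flat,\pi^\flat)$ and $(\phi^\sharp,\pi^\sharp)$ correspond to the sources $\rho^\flat g$ and $\rho^\sharp g$. By \eqref{eq:split}, \eqref{eq:stokes} and the embedding $W^{1,4/3}\subset L^4$,
\begin{equation}\label{eq:phisplit}
\|(\nabla\phi^\flat,\pi^\flat)\|_{H^1}\leq C\sqrt M\|g\|_\rho,\qquad
\|(\nabla\phi^\sharp,\pi^\sharp)\|_{L^4}\leq C\eps\|g\|_\rho\leq C\sqrt K .
\end{equation}
In particular $\|\nabla\phi^\flat\|\leq\|\nabla\phi\|+C\eps\|g\|_\rho$. Then \eqref{eq:tri1} follows from $\|\nabla\phi^\flat\|_{L^4}^2\leq C\|\nabla\phi^\flat\|\,\|\nabla\phi^\flat\|_{H^1}$. For \eqref{eq:tri2}, we apply \eqref{eq:clms} to $\pi^\flat$, and bound the remaining part by $\|\pi^\sharp\|_{L^4}\|\nabla\phi\|_{L^4}\|\nabla v\|$. Finally, for $v\in\cV$, integration by parts gives
$$\int_\Omega(-\Delta\phi+\nabla\pi)\cdot(v\cdot\nabla\phi)=\int_\Omega\partial_lv^k\,\partial_k\phi\cdot\partial_l\phi-\int_\Omega\pi\,\partial_iv^k\partial_k\phi^i,$$
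whence \eqref{eq:tri3}. It extends to $v\in V$ because $q>2$ implies $\rho g\in L^s$ for some $s>4/3$.
\end{proof}

\subsection{A priori estimates}

Consider a positive admissible initial density in $C^\infty(\overline\Omega)$ and an initial velocity in $\cV$, with zero momentum on the torus. By \cite{LS,AKM}, these data generate a global solution such that $\rho$ is $C^1$ and $u_t,\nabla^2u,\nabla P\in L^s((0,T)\times\Omega)$ for all finite $s$ and $T$. Differentiating in time and using the regularity theory of the Stokes system shows that $u_{tt}$, $\nabla^2u_t$, $\nabla P_t$, $\nabla^3u$ and $\nabla^2P$ are square integrable on $(t_0,T)\times\Omega$ for $t_0>0$. This justifies the computations below. We call such solutions \emph{regular}. We normalize $P$ to have mean value zero and set
$$Y:=1+\|\nabla u\|^2,\qquad h:=\|\dot u\|_\rho,\qquad j:=\|\nabla\dot u\|.$$
Since $\dot u$ vanishes on $\partial\Omega$, or $\int\rho\dot u=0$ on the torus, we have $h\leq Cj$.

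\begin{proposition}\label{p:diff}
If $k_0$ is large enough, the following holds for every regular solution and every $p\in\cG$. On any time interval where $Y\leq2e^{2p}$, we have
\begin{equation}\label{eq:A}
Y'+h^2\leq CMY^2,
\end{equation}
and there is a function $W$ such that
\begin{equation}\label{eq:B}
\tfrac12h^2+MY^2\leq W\leq C(h^2+MY^2)\quad\hbox{and}\quad W'+j^2\leq C\,\frac{W^2}Y\,.
\end{equation}
\end{proposition}

\begin{proof}
The momentum equation reads $\rho\dot u=\Delta u-\nabla P$. So Lemma \ref{l:tri} applies with $g=-\dot u$, $\nabla\phi=\nabla u$ and $\pi=P$, and
$$K\leq\sqrt M\,h\,(\sqrt Y+\eps h).$$
The square of a trace free $2\times2$ matrix is a multiple of the identity. Hence
\begin{equation}\label{eq:cubic}
\partial_ku^i\,\partial_ku^l\,\partial_lu^i=\partial_ku^i\,\partial_iu^l\,\partial_lu^k=0 .
\end{equation}
Testing the momentum equation with $\dot u$, and using $\dive\dot u=\partial_iu^k\partial_ku^i$, we get
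\begin{equation}\label{eq:first}
\tfrac12Y'+h^2=B:=\int_\Omega P\,\partial_iu^k\partial_ku^i .
\end{equation}
By \eqref{eq:tri2}, $|B|\leq C\sqrt M\,hY+C\eps\sqrt{MY}\,h^2$. Now $\eps\sqrt{MY}\leq\sqrt2\,pe^{-2p}$ is as small as we wish if $k_0$ is large. So there is $C_1\geq1$ such that
\begin{equation}\label{eq:boundB}
|B|\leq\tfrac14h^2+C_1MY^2,
\end{equation}
and \eqref{eq:A} follows.

Next, apply $D_t:=\partial_t+u\cdot\nabla$ to the momentum equation. As $D_t\rho=0$,
$$\rho D_t\dot u^i=\Delta\dot u^i-\partial_iD_tP-\partial_k\bigl((\partial_ku^l+\partial_lu^k)\partial_lu^i\bigr)+\partial_k(P\,\partial_iu^k).$$
By \eqref{eq:cubic}, we have $D_t\dive\dot u=2\,\partial_iu^k\partial_k\dot u^i$, so that
$$\int_\Omega D_tP\,\dive\dot u=B'-2\int_\Omega P\,\partial_iu^k\partial_k\dot u^i .$$
Testing with $\dot u$ therefore gives
$$\bigl(\tfrac12h^2-B\bigr)'+j^2=\int_\Omega(\partial_ku^l+\partial_lu^k)\,\partial_lu^i\,\partial_k\dot u^i-3\int_\Omega P\,\partial_iu^k\partial_k\dot u^i .$$
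By \eqref{eq:tri1}, and \eqref{eq:tri2} with $v=\dot u$, the right-hand side is at most $CKj$. Since $\eps^2MY\leq1$, we obtain
$$(h^2-2B)'+j^2\leq CK^2\leq C\bigl(Mh^2Y+h^4/Y\bigr).$$
Set $W:=h^2-2B+3C_1MY^2$. The bounds on $W$ follow from \eqref{eq:boundB}. Finally, $(MY^2)'\leq CM^2Y^3$ by \eqref{eq:A}, which gives the last inequality of \eqref{eq:B}.
\end{proof}

\begin{proposition}\label{p:global}
For every regular solution and $0\leq t_0<T$, the quantity $\sup_{t\geq t_0}Y(t)$ is bounded in terms of $\rho_0$ and of upper bounds for $Y(t_0)$ and for the initial energy. The same holds, with a bound that also depends on $T$, for
\begin{equation}\label{eq:global}
\sup_{t_0<t<T}(t-t_0)h^2+\int_{t_0}^T\bigl(h^2+(t-t_0)j^2\bigr)dt .
\end{equation}
\end{proposition}

\begin{proof}
Let $p\in\cG$ be such that $Y(t_0)\leq e^p$ and $Y$ reaches the value $e^{2p}$ after $t_0$. There is an open interval on which $e^p<Y<e^{2p}$ and along which $Y$ climbs from $e^p$ to $e^{2p}$. On this interval, \eqref{eq:A} gives $(\log Y)'\leq CM\|\nabla u\|^2$. So the integral of $\|\nabla u\|^2$ over it is at least $p/(CM(p))$. The intervals belonging to different $p\in\cG$ are disjoint. By \eqref{eq:energy} and \eqref{eq:sum}, this bounds $p$, hence $\sup_{t\geq t_0}Y$.

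Now fix $p\in\cG$ such that $e^{2p}$ exceeds this bound. Then \eqref{eq:A} and \eqref{eq:B} hold on $(t_0,\infty)$. The former bounds $\int_{t_0}^TW\,dt$, and the latter gives
$$\bigl((t-t_0)W\bigr)'+(t-t_0)j^2\leq W+CW\cdot(t-t_0)W .$$
We conclude by Gronwall's lemma if $t_0>0$. The case $t_0=0$ follows by continuity of~$Y$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:1}}\label{ss:exist}

Choose $u_0^n\in\cV$ converging to $u_0$ in $L^2(\rho_0\,dx)$, and in $V$ if $u_0\in V$. Let $\rho_0^n:=\chi_{\delta_n}*\rho_0+\delta_n$, where $\chi_\delta$ is a standard mollifier. We let $\delta_n\in(0,1)$ tend to $0$ so fast that
$$\|\rho_0^n-\rho_0\|_{L^q}\bigl(1+\|u_0^n\|_{L^\infty}^2\bigr)\to0 .$$
By \eqref{eq:tail0} and Jensen's inequality, $\rho_0^n$ is admissible for large $n$. On the torus, we subtract from $u_0^n$ a constant, which tends to $0$, to have $\int\rho_0^nu_0^n=0$. Let $(\rho^n,u^n)$ be the corresponding regular solutions. Their initial energies tend to $\|u_0\|_{\rho_0}^2$.

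Let $0<t_0<T$. By \eqref{eq:energy}, each $Y^n$ is bounded at some time in $(0,t_0/2)$, uniformly in $n$. Proposition \ref{p:global} then bounds $h^n$ in $L^\infty(t_0,T)$ and $j^n$ in $L^2(t_0,T)$. Moreover, \eqref{eq:stokes} and \eqref{eq:split} give, for $2<s<q$,
\begin{equation}\label{eq:W2}
\|u\|_{W^{2,4/3}}\leq Ch\quad\hbox{and}\quad\|u\|_{W^{2,s}}\leq C\|\rho\dot u\|_{L^s}\leq Ch^\theta j^{1-\theta}
\end{equation}
for some $\theta\in(0,1)$. In the last step we interpolated between $L^{4/3}$ and $L^{s_1}$ with $s<s_1<q$. It follows that $u^n\cdot\nabla u^n$, and thus $u^n_t$, is bounded in $L^2(t_0,T;H^1)$.

As $W^{2,4/3}$ is compactly embedded in $H^1$, a subsequence satisfies, for all $0<t_0<T$,
\begin{equation}\label{eq:conv}
u^n\to u\ \hbox{ in }\ C([t_0,T];V),\qquad\dot u^n\rightharpoonup\dot u\ \hbox{ in }\ L^2(t_0,T;H^1_0).
\end{equation}
We may also assume that $u^n\rightharpoonup u$ in $L^2(0,T;V)$ and that $\rho^n\to\rho$ weakly-$*$ in $L^\infty(\R_+;L^q)$. This is enough to pass to the limit in the equations, because $\rho^nu^n$ and $\rho^nu^n\otimes u^n$ are bounded in $L^\infty(\R_+;L^1)$ and so contribute $O(t_0)$ on $(0,t_0)$. Thus $(\rho,u)$ is a global weak solution with the stated regularity for positive times, and $\rho\in C([0,\infty);L^q)$ by \eqref{eq:flow}.

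For $t>0$, the equation $\rho\dot u=\Delta u-\nabla P$ holds almost everywhere and may be tested with $u$ and with $\dot u$. This gives the energy balance between positive times, and \eqref{eq:first}. In particular, \emph{the limit solution satisfies \eqref{eq:A}} wherever $Y\leq2e^{2p}$.

By construction $\|u(t)\|_{\rho(t)}\leq\|u_0\|_{\rho_0}$. On the other hand, for $\psi\in\cV$,
$$\|u(t)\|_{\rho(t)}^2\geq\int_\Omega\rho(t)\bigl(2u(t)\cdot\psi-|\psi|^2\bigr)\ \xrightarrow[t\to0]{}\ \|u_0\|_{\rho_0}^2-\|u_0-\psi\|_{\rho_0}^2 .$$
So the energy is continuous at $t=0$, and \eqref{eq:energy} holds. Finally, if $u_0\in V$, we apply Proposition \ref{p:global} with $t_0=0$. Then $u\in L^\infty(\R_+;V)$, and \eqref{eq:W2} shows that $t^{(1-\theta)/2}u\in L^2(0,T;W^{2,s})$. Hence $u\in L^1(0,T;W^{2,s})$.\qed

\section{More estimates}\label{s:more}

From now on, $(\rho,u)$ is the solution constructed in Subsection \ref{ss:exist}.

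\subsection{A bound that is linear in the dissipation}

Gronwall's lemma applied to \eqref{eq:A} gives bounds that are exponential in $M\int Y\,dt$. These are too large for our purpose. The following quotients behave much better.

\begin{proposition}\label{p:linear}
Let $p\in\cG$ and $e^{-3p}<t_0<t_1$. If $Y\leq e^{2p}$ on $[t_0-e^{-3p},t_1]$, then
\begin{equation}\label{eq:linear}
\int_{t_0}^{t_1}\Bigl(\frac{h^2}Y+\frac j{\sqrt Y}\Bigr)dt\leq C\Bigl(p+M\int_{t_0}^{t_1}Y\,dt\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
The bound for $h^2/Y$ follows by dividing \eqref{eq:A} by $Y$. For the other term, by \eqref{eq:conv} and weak lower semicontinuity, it suffices to consider a regular solution with $Y\leq2e^{2p}$ on the same interval.

The integral of $MY$ over $[t_0-e^{-3p},t_0]$ is at most $2p^2e^{-p}$. So \eqref{eq:A} and the upper bound on $W$ give
$$\int_{t_0-e^{-3p}}^{t}\frac WY\,d\tau\leq C\Bigl(p+M\int_{t_0}^tY\,d\tau\Bigr)\quad\hbox{for }\ t\in[t_0,t_1].$$
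Taking $t=t_0$, we find $t_*\in[t_0-e^{-3p},t_0]$ with $W(t_*)\leq Cpe^{5p}$. Dividing the last inequality of \eqref{eq:B} by $W\geq1$ then yields
$$\int_{t_*}^{t_1}\frac{j^2}W\,dt\leq\log W(t_*)+C\int_{t_*}^{t_1}\frac WY\,dt\leq C\Bigl(p+M\int_{t_0}^{t_1}Y\,dt\Bigr).$$
It remains to write $2j/\sqrt Y\leq W/Y+j^2/W$.
\end{proof}

\subsection{Potential estimates with a degenerate weight}

The Riesz potential of an $L^2$ function just fails to be bounded. For a product $ma$ with $m$ bounded and $a\in H^1$, one can bound it without any logarithm, even if $m$ vanishes.

\begin{lemma}\label{l:pot}
Let $0\leq m\leq M$, $a\in H^1_0$, $R>0$ and $\beta:=\sqrt M\|a\|_m+MR\|\nabla a\|$. Then
\begin{equation}\label{eq:pot1}
\sup_x\int_{|x-x'|<R}\frac{m(x')|a(x')|}{|x-x'|}\,dx'\leq C\beta,
\end{equation}
and, for all $f,g\geq0$,
\begin{equation}\label{eq:pot2}
\iint_{|x-x'|<R}\frac{|a(x)|\,f(x)\,g(x')}{|x-x'|}\,m(x)m(x')\,dx\,dx'\leq C\beta\,\|f\|_m\|g\|_m .
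\end{equation}
\end{lemma}

\begin{proof}
We may assume that $R\leq\operatorname{diam}\Omega$. Let $U$ be the disc of center $x$ and radius $R$. On the torus we lift the functions to $\R^2$, where $U$ covers each point a bounded number of times. Let $\alpha$ be the mean value of $|a|$ on $U$. The Sobolev--Poincar\'e inequality gives
$$\bigl\||a|-\alpha\bigr\|_{L^s(U)}\leq CR^{2/s}\|\nabla a\|\quad\hbox{for }\ s=2,4.$$
Using $s=4$, we see that $|a|-\alpha$ contributes at most $CMR\|\nabla a\|$ to \eqref{eq:pot1}. Using $s=2$, we get
$$\alpha\Bigl(\int_Um\Bigr)^{1/2}\leq C\bigl(\|a\|_m+\sqrt MR\|\nabla a\|\bigr).$$
Then \eqref{eq:pot1} follows from
$$\int_U\frac{m(x')}{|x-x'|}\,dx'\leq\inf_{\ell>0}\Bigl(2\pi M\ell+\frac1\ell\int_Um\Bigr)\leq C\sqrt M\Bigl(\int_Um\Bigr)^{1/2}.$$

For \eqref{eq:pot2}, we write $|a(x)|\leq\min(|a(x)|,|a(x')|)+|a(x)-a(x')|$. This yields two integral operators on $L^2(m\,dx)$. The first has a symmetric kernel, and its norm is at most $C\beta$ by \eqref{eq:pot1} and Schur's test. The square of the Hilbert--Schmidt norm of the second is at most
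$$M^2\int_{|z|<R}\frac{\|a(\cdot+z)-a\|^2}{|z|^2}\,dz\leq\pi M^2R^2\|\nabla a\|^2 .$$
This proves \eqref{eq:pot2}.
\end{proof}

\subsection{The Lipschitz bound}

For bounded densities, the next inequality is due to \cite{HSWZ1} in the plane and to \cite{Wang} in bounded domains, as is the argument for \eqref{eq:pot1}. We need to know how it depends on $M$.

\begin{proposition}\label{p:lip}
For almost all $t>0$ and all $p\geq1$,
\begin{equation}\label{eq:lip}
\|\nabla u\|_{L^\infty}\leq C\sqrt M\bigl(h+Y^{1/4}j^{1/2}+\eps j\bigr).
\end{equation}
\end{proposition}

\begin{proof}
We have $-\nabla u=\nabla S(\rho^\flat\dot u)+\nabla S(\rho^\sharp\dot u)$. Fix $s\in(2,r)$. By \eqref{eq:stokes} and the admissibility of $\rho$,
$$\|\nabla S(\rho^\sharp\dot u)\|_{L^\infty}\leq C\|\rho^\sharp\dot u\|_{L^s}\leq C\eps^2j .$$
In particular $\|\nabla S(\rho^\flat\dot u)\|\leq\sqrt Y+C\eps^2j$. Lemma \ref{l:two} and \eqref{eq:pot1} now give, for all $R>0$,
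$$\|\nabla S(\rho^\flat\dot u)\|_{L^\infty}\leq C\bigl(\sqrt M\,h+MRj+R^{-1}(\sqrt Y+\eps^2j)\bigr).$$
We obtain \eqref{eq:lip} by optimizing in $R$.
\end{proof}

\section{Uniqueness of weak solutions}\label{s:uniq}

Let $(\wt\rho,\wt u)$ be any weak solution on $(0,T)$ with the same data as $(\rho,u)$, and let $\wt Y:=1+\|\nabla\wt u\|^2$. In this section, $C$ may also depend on $T$ and on the norms of the two solutions listed in Definition \ref{def:weak}.

\subsection{Comparing the momenta in a negative norm}

Let $X$ and $\wt X$ be the flows of $u$ and $\wt u$, so that $\rho\circ X=\wt\rho\circ\wt X=\rho_0$; see \eqref{eq:flow}. We set
$$\zeta:=\wt u\circ\wt X-u\circ X,\qquad\xi(t):=\int_0^t\zeta\,d\tau,\qquad g:=\zeta\circ\wt X^{-1},\qquad\phi:=S(\wt\rho g).$$
Note that $|\wt X-X|\leq|\xi|$, and that $\int\wt\rho g=0$ on the torus. By definition,
\begin{equation}\label{eq:phi}
\int_\Omega\nabla\phi:\nabla\psi=\int_\Omega\rho_0\,\zeta\cdot(\psi\circ\wt X)\quad\hbox{for all }\ \psi\in V.
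\end{equation}
We measure the distance between the two solutions by
$$N:=\|\nabla\phi\|,\qquad D:=\|\zeta\|_{\rho_0}=\|g\|_{\wt\rho},\qquad\Xi:=\|\xi\|_{\rho_0}.$$
The kinetic energies are bounded, so $D\leq C$ and $\Xi\leq C$. Moreover $\Xi'\leq D$.

\begin{proposition}\label{p:stab}
After modification on a null set, $N^2$ is locally absolutely continuous on $(0,T]$. For almost all $t$ and all $p\geq1$,
\begin{equation}\label{eq:stab}
\tfrac12(N^2)'+D^2\leq C\sqrt M\Bigl((h+Y^{1/4}j^{1/2})\,\Xi D+j\,\Xi N+\wt Y^{1/2}ND+\eps\bigl(j+\wt Y^{1/2}\bigr)\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the equation for $\phi$.} For $\psi\in\cV$, the right-hand side of \eqref{eq:phi} equals
$$\int_\Omega\wt\rho\,\wt u\cdot\psi-\int_\Omega\rho_0\,(u\circ X)\cdot(\psi\circ\wt X).$$
We differentiate the first term by means of \eqref{eq:weak}. For the second, we use $\partial_t(u\circ X)=\dot u\circ X$ and $\partial_t(\psi\circ\wt X)=(\wt u\cdot\nabla\psi)\circ\wt X$. We also have
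$$\int_\Omega\rho_0(\dot u\circ X)\cdot(\psi\circ X)=-\int_\Omega\nabla u:\nabla\psi .$$
Altogether, in the sense of distributions on $(0,T)$,
\begin{multline}\label{eq:dphi}
\frac d{dt}\int_\Omega\nabla\phi:\nabla\psi+\int_\Omega\nabla(\wt u-u):\nabla\psi\\
=\int_\Omega\wt\rho g\cdot(\wt u\cdot\nabla\psi)-\int_\Omega\rho_0(\dot u\circ X)\cdot(\psi\circ\wt X-\psi\circ X).
\end{multline}
Since $q>2$ and $\|g\|_{L^s}\leq\|u\|_{L^s}+\|\wt u\|_{L^s}$ for all $s$, we have $\|\wt\rho g\otimes\wt u\|\leq C(Y+\wt Y)$. The last integral is at most $Ch\|\nabla\psi\|$, by \eqref{eq:split}. Hence $\phi\in W^{1,1}(t_0,T;V)$ for all $t_0>0$, and we may take $\psi=\phi(t)$. By \eqref{eq:phi},
$$\int_\Omega\nabla(\wt u-u):\nabla\phi=D^2-\int_\Omega\rho_0\,\zeta\cdot(u\circ\wt X-u\circ X).$$
We arrive at $\frac12(N^2)'+D^2=I_1+I_2-I_3$, where
\begin{gather*}
I_1:=\int_\Omega\rho_0\,\zeta\cdot(u\circ\wt X-u\circ X),\qquad I_2:=\int_\Omega\wt\rho g\cdot(\wt u\cdot\nabla\phi),\\
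I_3:=\int_\Omega\rho_0(\dot u\circ X)\cdot(\phi\circ\wt X-\phi\circ X).
\end{gather*}

\emph{Step 2: the terms $I_1$ and $I_2$.} We have $|I_1|\leq\|\nabla u\|_{L^\infty}\Xi D$, and we apply \eqref{eq:lip}. By \eqref{eq:tri3},
$$|I_2|\leq C\sqrt M\,\wt Y^{1/2}D\,(N+\eps D).$$
As $D$ and $\Xi$ are bounded, both terms are controlled by the right-hand side of \eqref{eq:stab}.

\smallbreak
\emph{Step 3: the term $I_3$.} We may assume that $h>0$, and then $j>0$. Let $\phi^\flat:=S(\wt\rho^{\,\flat}g)$. In $I_3$, we replace first $\rho_0$ by $\rho_0^\flat$, then $\phi$ by $\phi^\flat$, and we call the result $I_3^\flat$. By \eqref{eq:split} and \eqref{eq:phisplit},
$$|I_3-I_3^\flat|\leq2\|\rho^\sharp\dot u\|_{L^{4/3}}\|\phi\|_{L^4}+2\|\rho\dot u\|_{L^{4/3}}\|\phi-\phi^\flat\|_{L^4}\leq C\eps hD\leq C\eps j,$$
and $\|\nabla\phi^\flat\|\leq N+C\eps$. Let
$$\delta:=|\wt X-X|\quad\hbox{and}\quad R:=\frac h{\sqrt M\,j}\,.$$
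We apply Lemma \ref{l:two} to $\phi^\flat$ at the points $X(y)$ and $\wt X(y)$, and make the change of variable $x'=\wt X(y')$. With a prime denoting evaluation at $y'$, this gives
\begin{equation}\label{eq:I3}
|I_3^\flat|\leq Ch\,\Xi\bigl(\sqrt M\,D+R^{-1}(N+\eps)\bigr)+CJ,
\end{equation}
where
$$J:=\iint_{2\delta<|X-\wt X'|<R}\frac{|\dot u\circ X|\;\delta\;|\zeta'|}{|X-\wt X'|}\,\rho_0^\flat(y)\rho_0^\flat(y')\,dy\,dy' .$$
The kernel of $J$ involves both flows, whereas we only control $\dot u$ against the density $\rho$. We therefore distinguish two cases, according to the displacement $\delta'$ of the particle $y'$. In both we use Lemma \ref{l:pot} with $m=\rho^\flat$ and $a=\dot u$. For the radii $R$ and $2R$ we have $\beta\leq3\sqrt M\,h$.

Where $2\delta'\geq|X-\wt X'|$, we have $\delta\leq\delta'\leq|\xi'|$. We integrate first in $y$ and use \eqref{eq:pot1} at the point $\wt X'$. This part of $J$ is at most
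$$C\sqrt M\,h\int_\Omega\rho_0|\xi||\zeta|\leq C\sqrt M\,h\,\Xi D .$$
Where $2\delta'<|X-\wt X'|$, we have $|X-X'|\leq\frac32|X-\wt X'|<2R$. So this part is at most
$$\frac32\iint_{|X-X'|<2R}\frac{|\dot u\circ X|\,|\xi|\,|\zeta'|}{|X-X'|}\,\rho_0^\flat(y)\rho_0^\flat(y')\,dy\,dy' .$$
Only the flow $X$ is left in the kernel. After changing variables, \eqref{eq:pot2} bounds this integral by $C\sqrt M\,h\,\Xi D$ as well. Since $h/R=\sqrt M\,j$, we conclude from \eqref{eq:I3} that
$$|I_3|\leq C\sqrt M\bigl(h\,\Xi D+j\,\Xi N+\eps j\bigr).$$
This completes the proof of \eqref{eq:stab}.
\end{proof}

\subsection{A rate at the initial time}

Set
$$Q(t):=\sup_{0<t'\leq t}\Bigl(N^2(t')+\int_0^{t'}D^2\,d\tau\Bigr).$$

\begin{lemma}\label{l:rate}
There is $\gamma\in(0,1/2)$ such that $Q(t)\leq Ct^{2\gamma}$ on $(0,T]$. Moreover, $\Xi^2(t)\leq tQ(t)$.
\end{lemma}

\begin{proof}
The second claim is the Cauchy--Schwarz inequality. As $D\leq C$, it remains to prove that $N\leq Ct^\gamma$. Let $\psi\in\cV$ satisfy $\|\nabla\psi\|=1$, with mean value zero on the torus. By \eqref{eq:phi},
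\begin{equation}\label{eq:init}
\int_\Omega\nabla\phi:\nabla\psi=\int_\Omega(\wt\rho\,\wt u-\rho u)\cdot\psi-\int_\Omega\rho_0(u\circ X)\cdot(\psi\circ\wt X-\psi\circ X).
\end{equation}
With $\sigma:=\frac{r-2}{2r-2}\in(0,\frac12)$, we have
$$\bigl\|\rho|u|^2\bigr\|\leq\bigl\|\rho|u|^2\bigr\|_{L^1}^\sigma\bigl\|\rho|u|^2\bigr\|_{L^r}^{1-\sigma}\leq CY^{1-\sigma},$$
and likewise for $(\wt\rho,\wt u)$. Since $Y$ and $\wt Y$ are integrable, \eqref{eq:weak} shows that the first term on the right of \eqref{eq:init} is $O(t^\sigma)$.

Next, $\|\psi\circ X-\psi\|_{L^1}\leq\int_0^t\|u\cdot\nabla\psi\|_{L^1}\,d\tau\leq C\sqrt t$, and the same holds for $\wt X$. Interpolating with the bound $\|\psi\|_{L^8}\leq C$ gives
$$\|\psi\circ\wt X-\psi\circ X\|_{L^4}\leq Ct^{1/14}.$$
As $\|\rho u\|_{L^{4/3}}\leq C$, the lemma follows with $\gamma=\min(\sigma,1/14)$.
\end{proof}

\subsection{The proof of uniqueness}

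The function $Q$ is continuous and nondecreasing, and it tends to $0$ at $t=0$. Assume by contradiction that $Q(T)>0$.

\subsubsection{Choosing the exponent}

For every large dyadic $p$, let $t_p$ be the first time at which $Q=e^{-\gamma p}$. By Lemma \ref{l:rate}, we have $t_p\geq e^{-p}$ for large $p$. Define
$$E_p:=(t_p,t_{p/2})\quad\hbox{and}\quad F_p:=\bigl\{t\in(0,T):\ e^{\gamma p/8}<tY(t)<e^{\gamma p/4}\bigr\}.$$
As $p$ runs over dyadic numbers, the sets $E_p$ are pairwise disjoint, and so are the sets $F_p$. Hence
$$\sum_p\int_{E_p\cup F_p}(Y+\wt Y)\,dt<\infty .$$
Let $\Lambda\geq1$ be a constant, to be fixed below independently of $p$. By \eqref{eq:sum}, there are arbitrarily large $p\in\cG$ such that
\begin{equation}\label{eq:cheap}
M\int_{E_p\cup F_p}(Y+\wt Y)\,dt\leq\Lambda^{-3}p .
\end{equation}
We take such a $p$, as large as needed.

\subsubsection{A pointwise bound on $Y$}

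We claim that, if $\Lambda$ is large enough,
\begin{equation}\label{eq:nospike}
tY(t)\leq e^{\gamma p/4}\quad\hbox{and}\quad Y(t)\leq e^{2p}\qquad\hbox{for }\ \tfrac12e^{-p}\leq t<T .
\end{equation}
The second inequality follows from the first. There is a time in $[\frac14e^{-p},\frac12e^{-p}]$ at which $tY\leq2\int_0^TY\,d\tau<e^{\gamma p/8}$. If the claim failed, $tY$ would later climb from $e^{\gamma p/8}$ to $e^{\gamma p/4}$ along an interval contained in $F_p$. On that interval we have $1/t\leq Y\leq e^{2p}$, so \eqref{eq:A} gives
$$\bigl(\log(tY)\bigr)'\leq t^{-1}+CMY\leq CMY .$$
By \eqref{eq:cheap}, we would get $\gamma/8\leq C\Lambda^{-3}$, which is false for large $\Lambda$.

\subsubsection{The Gronwall argument}

On $E_p$, set
$$\kappa:=\Lambda^2MY\quad\hbox{and}\quad Z:=N^2+\kappa\,\Xi^2 .$$
From \eqref{eq:stab} and Young's inequality,
$$(N^2)'+\tfrac32D^2\leq CM(h^2+\sqrt Yj)\,\Xi^2+C\sqrt M\,j\,\Xi N+CM\wt YN^2+\omega,$$
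where $\omega:=C\eps\sqrt M(j+\wt Y^{1/2})$. By \eqref{eq:nospike}, we may use \eqref{eq:A}, which gives $\kappa'\leq CMY\kappa$. Together with $\Xi'\leq D$, this yields
$$(\kappa\,\Xi^2)'\leq(CMY+2\kappa)\,\kappa\,\Xi^2+\tfrac12D^2 .$$
Now $M\Xi^2\leq\Lambda^{-2}Z/Y$ and $\sqrt M\,\Xi N\leq\Lambda^{-1}Z/\sqrt Y$. Adding the two inequalities, we obtain
\begin{equation}\label{eq:Z}
Z'+D^2\leq\Gamma Z+\omega\quad\hbox{with}\quad
\Gamma:=\frac C\Lambda\Bigl(\frac{h^2}Y+\frac j{\sqrt Y}\Bigr)+C\Lambda^2M(Y+\wt Y).
\end{equation}
Thanks to \eqref{eq:nospike}, Proposition \ref{p:linear} applies on $E_p$. With \eqref{eq:cheap}, it gives
$$\int_{E_p}\Bigl(\frac{h^2}Y+\frac j{\sqrt Y}\Bigr)dt\leq Cp,\qquad\hbox{hence}\qquad\int_{E_p}\Gamma\,dt\leq\frac{Cp}\Lambda\,.$$
We now fix $\Lambda$ so large that \eqref{eq:nospike} holds and the last integral is at most $\gamma p/8$.

Since $M\leq p^2$ and $\sqrt Y\leq e^p$, we have for large $p$
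$$\int_{E_p}\omega\,dt\leq Cpe^{-3p}(pe^p+1)\leq e^{-p}.$$
By Lemma \ref{l:rate} and \eqref{eq:nospike},
$$Z(t_p)\leq\bigl(1+\Lambda^2M\,t_pY(t_p)\bigr)Q(t_p)\leq2\Lambda^2p^2e^{-3\gamma p/4}.$$
Applying Gronwall's lemma to \eqref{eq:Z}, we conclude that
$$e^{-\gamma p/2}=Q(t_{p/2})\leq Q(t_p)+e^{\gamma p/8}\bigl(Z(t_p)+e^{-p}\bigr)\leq4\Lambda^2p^2e^{-5\gamma p/8}.$$
This is impossible for large $p$.

\smallbreak
Therefore $Q\equiv0$. It follows that $\phi=0$, and that $\zeta=0$ and $\wt X=X$ almost everywhere on $\{\rho_0>0\}$. Both densities are images of the measure $\rho_0\,dy$ by the respective flows, so $\wt\rho=\rho$. Equation \eqref{eq:dphi} reduces to $\int\nabla(\wt u-u):\nabla\psi=0$ for all $\psi\in\cV$. Hence $\wt u-u$ is constant in space. It vanishes by the boundary condition or, on the torus, because both momenta are zero.\qed

\subsection{Continuous dependence and generic densities}

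To complete the proof of Theorem \ref{thm:2}, let $u_0^n\to u_0$ in $L^2_\sigma(\rho_0)$ and let $(\rho^n,u^n)$ be the corresponding solutions. On the torus the momenta converge, so we may again assume that they vanish. The bounds on $[t_0,T]$ from Subsection \ref{ss:exist} depend on the initial velocity only through its energy. Thus every subsequence has a further subsequence that converges, as in that subsection, to a weak solution with data $(\rho_0,u_0)$. By uniqueness the limit is $(\rho,u)$.

The mass equation shows that $\rho^n(T)\rightharpoonup\rho(T)$ in $L^q$. By \eqref{eq:conv}, the kinetic energies at time $T$ then converge. So \eqref{eq:energy} gives $\int_0^T\|\nabla u^n\|^2dt\to\int_0^T\|\nabla u\|^2dt$, and the weak convergence in $L^2(0,T;V)$ is strong.\qed

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Denote by $\mathcal O(\rho_0)$ the integral in \eqref{eq:osgood}. Rearrangement is a contraction in $L^q$. By Fatou's lemma, $\mathcal O$ is therefore lower semicontinuous on the nonnegative cone of $L^q$. Hence
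$$\bigcap_{k\geq1}\bigl\{\rho_0\not\equiv0:\ \mathcal O(\rho_0)>k\bigr\}$$
is a $G_\delta$ set. It is dense because it contains all nonzero bounded densities, and Theorem \ref{thm:2} applies to each of its elements.
\end{proof}

\section{Appendix}

We first recall what we need about the Stokes system. For $f\in L^s(\Omega)$ with $1<s<\infty$, we denote by $\phi=Sf$ and $\pi$ the solution of
$$-\Delta\phi+\nabla\pi=f,\qquad\dive\phi=0,\qquad\phi|_{\partial\Omega}=0,\qquad\int_\Omega\pi=0 .$$
On the torus, we subtract from $f$ its mean value and require $\int\phi=0$. One has (see \cite{Galdi})
\begin{equation}\label{eq:stokes}
\|\phi\|_{W^{2,s}}+\|\pi\|_{W^{1,s}}\leq C_s\|f\|_{L^s}.
\end{equation}
The kernel $G$ of $S$ satisfies
\begin{equation}\label{eq:green}
|\nabla_x^kG(x,x')|\leq C|x-x'|^{-k}\quad\hbox{for }\ k=1,2 .
\end{equation}
For smooth bounded domains, see \cite{Sol}, and also \cite{CK} for $k=1$. On the torus, $G$ differs from the fundamental solution in the plane by a smooth function near the diagonal.

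Next, by the div-curl lemma of \cite{CLMS} and the embedding $H^1\subset BMO$,
\begin{equation}\label{eq:clms}
\Bigl|\int_\Omega\pi\,\partial_iv^k\partial_k\phi^i\Bigr|\leq C\|\pi\|_{H^1}\|\nabla v\|\,\|\nabla\phi\|
\end{equation}
for $\pi\in H^1$, $v\in H^1_0$ and $\phi\in V\cap W^{1,4}$. Indeed, $\nabla v^k$ is curl free and $\partial_k\phi$ is divergence free. In a domain, one extends $v$ and $\phi$ by zero, and $\pi$ to a function of $H^1(\R^2)$.

We also use the theory of R.J.~DiPerna and P.-L.~Lions \cite{DL}. Every $u\in L^2(0,T;V)$ has a flow $X$ such that $X(t,\cdot)$ is a measure preserving bijection of $\Omega$, up to null sets. The mass equation with datum $\rho_0\in L^2$ has a unique solution in $L^\infty(0,T;L^2)$. For almost all $y$,
\begin{equation}\label{eq:flow}
X(t,y)=y+\int_0^tu(\tau,X(\tau,y))\,d\tau\quad\hbox{and}\quad\rho(t,X(t,y))=\rho_0(y).
\end{equation}
In a domain, this is applied to the extensions by zero, which solve the mass equation in $\R^2$ by Hardy's inequality.

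Finally, we prove the two-point estimate used in Sections \ref{s:more} and \ref{s:uniq}.

\begin{lemma}\label{l:two}
Let $f\in L^2$, $\phi=Sf$ and $R>0$. For all $x,\wt x\in\Omega$, with $\delta:=|\wt x-x|$,
$$|\phi(\wt x)-\phi(x)|\leq C\delta\biggl(\int_{2\delta<|x-x'|<R}\frac{|f(x')|}{|x-x'|}\,dx'+\|f\|+R^{-1}\|\nabla\phi\|\biggr).$$
\end{lemma}

\begin{proof}
We may assume that $R\geq2\delta>0$, since otherwise replacing $R$ by $2\delta$ decreases the right-hand side. Let $U_\ell:=\{z\in\Omega:|z-x|<\ell\}$. Morrey's inequality, applied to the extension of $\phi$ by zero or to its periodic lift, gives
$$|\phi(\wt x)-\phi(x)|\leq C\delta^{1/2}\|\nabla\phi\|_{L^4(U_\delta)}.$$
Let $f_1$, $f_2$ and $f_3$ be the restrictions of $f$ to $U_{2\delta}$, $U_R\setminus U_{2\delta}$ and $\Omega\setminus U_R$. By \eqref{eq:stokes},
$$\|\nabla Sf_1\|_{L^4}\leq C\|f_1\|_{L^{4/3}}\leq C\delta^{1/2}\|f\|.$$
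By \eqref{eq:green}, $|\nabla Sf_2|$ is bounded on $U_\delta$ by a multiple of the integral in the statement.

It remains to bound $\nabla Sf_3$ on $U_{R/2}\supset U_\delta$. We may assume that $R\leq\operatorname{diam}\Omega$, for otherwise $f_3=0$. Then $|U_{R/2}|\geq R^2/C$. For $z,z'\in U_{R/2}$ and $x'\notin U_R$, we have
$$|\nabla_xG(z,x')-\nabla_xG(z',x')|\leq CR\,|x-x'|^{-2}.$$
If $|x-x'|/R$ is large, this follows from \eqref{eq:green} with $k=2$, by joining $z$ to $z'$ with a path in $\Omega$ of length at most $CR$. Otherwise it follows from the case $k=1$. By the Cauchy--Schwarz inequality, the oscillation of $\nabla Sf_3$ on $U_{R/2}$ is thus at most $C\|f\|$. Furthermore,
$$\|\nabla Sf_3\|_{L^2(U_{R/2})}\leq\|\nabla\phi\|+CR^{1/2}\|f_1+f_2\|_{L^{4/3}}\leq\|\nabla\phi\|+CR\|f\|.$$
Hence $|\nabla Sf_3|\leq C(\|f\|+R^{-1}\|\nabla\phi\|)$ on $U_{R/2}$, which completes the proof.
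\end{proof}

\end{document}
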